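\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dpm}{\{1,-1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sign}{\mathsf{sign}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Loss}{\mathcal{L}}
\newcommand{\tn}[1]{\|#1\|_{\mathbb{T}}}

\title{Solving the Chow Parameters Problem in Fully Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

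\begin{abstract}
We give a fully polynomial approximation scheme for the Chow parameters problem, which asks to recover a linear threshold function from its Fourier coefficients of degree $0$ and $1$. For a linear threshold function $f$ on $n$ Boolean variables we prove the following.
\begin{itemize}
\item From the Chow parameters of $f$, a linear threshold function that is $\eps$-close to $f$ can be computed deterministically in time $\poly(n,1/\eps)$.
\item Every bounded function whose Chow parameters are within $\eps^{O(\log\log(1/\eps))}$ of those of $f$ is $\eps$-close to $f$. The exponent is optimal up to a constant factor.
\end{itemize}
The previous bounds, due to De, Diakonikolas, Feldman and Servedio, were $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$ and $\eps^{O(\log^2(1/\eps))}$. Our theorems settle two problems left open by their work. They also yield low-weight approximators with the optimal dependence on $\eps$.

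The algorithm rests on a structural theorem: if a $\rho$ fraction of the subsets of a list of numbers have the same sum, then the list has at most $\rho^{-O(1)}$ distinct subset sums. One step of its proof resembles, with entropy in place of variance, the reduction to the regular case that Harsha, Klivans and Meka used to bound the sensitivity of threshold functions.
\end{abstract}

\section{Introduction}

\subsection{Background}
A linear threshold function (LTF) is a function $f:\dpm^n\to\dpm$ of the form $f(x)=\sign(w_0+w_1x_1+\dots+w_nx_n)$. Chow~\cite{Chow} showed in 1961 that an LTF is determined by its mean together with its correlations with the $n$ variables. His proof gives no way of finding weights from these $n+1$ numbers. That task is the \emph{Chow parameters problem}. It has been studied in circuit design, in learning theory, and in voting theory, where it amounts to designing a weighted vote that gives each voter a prescribed power. We refer to~\cite{OS} for its history.

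O'Donnell and Servedio~\cite{OS} found an $\eps$-approximate solution in time $\poly(n)\cdot2^{2^{\tilde O(1/\eps^2)}}$. De, Diakonikolas, Feldman and Servedio~\cite{DDFS} reduced this to $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$, by way of a robust form of Chow's theorem. They left open whether time $\poly(n,1/\eps)$ is possible, and what the best robust form of Chow's theorem is. In this paper we answer both questions (Theorems~\ref{thm:alg} and~\ref{thm:robust}).

An answer to the second question does not answer the first. The algorithm of~\cite{DDFS} pays polynomially for the precision to which it matches the Chow parameters, and the precision that is needed is superpolynomial in $1/\eps$.

\subsection{Main Definitions and Results}
Throughout, $X=(1,X_1,\dots,X_n)$, where $(X_1,\dots,X_n)$ is uniform on $\dpm^n$. We write $g(X)$ for $g(X_1,\dots,X_n)$, so that an LTF is $\sign(w\cdot X)$ with $w\in\R^{n+1}$.

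\begin{definition}[Chow parameters]
The vector of Chow parameters of $g:\dpm^n\to\R$ is
$$\chi(g)=\E[\,g(X)\,X\,]\in\R^{n+1}.$$
\end{definition}

Our main result is the following. Here and below $0<\eps\le1/16$, and $\|\cdot\|$ is the Euclidean norm.

\begin{theorem}[reconstruction]\label{thm:alg}
There are a constant $C$ and a deterministic algorithm with the following property. Let $f$ be an LTF on $n$ variables. Given $\eps$ and a rational vector $\alpha$ with $\|\alpha-\chi(f)\|\le\eps^{C\log\log(1/\eps)}$, the algorithm outputs integer weights for an LTF $h$ with
$$\Pr[f(X)\ne h(X)]\le\eps.$$
Its running time is polynomial in $n$, $1/\eps$ and the bit length of $\alpha$.
\end{theorem}

The entries of $\chi(f)$ are multiples of $2^{-n}$, so on exact input the running time is $\poly(n,1/\eps)$. Such a running time was known for LTFs with polynomially bounded integer weights~\cite{DDFS}. We make no assumption on the weights.

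Our second result identifies the precision at which the Chow parameters determine $f$.

\begin{theorem}[robust Chow theorem]\label{thm:robust}
There is a constant $C$ such that for every LTF $f$ and every $g:\dpm^n\to[-1,1]$,
$$\|\chi(f)-\chi(g)\|\le\eps^{C\log\log(1/\eps)}\quad\Longrightarrow\quad \E|f(X)-g(X)|\le\eps.$$
\end{theorem}

As observed in~\cite{DDFS}, a construction of H{\aa}stad~\cite{Has} rules out any exponent $o(\log\log(1/\eps))$; see Remark~\ref{rem:tight}.

\subsection{Concentration and Subset Sums -- a structural result}
For $w\in\R^n$, let $\Sigma(w)=\{w\cdot b:b\in\{0,1\}^n\}$ be the set of subset sums, and let
$$\rho(w)=\max_z\Pr_{b\in\{0,1\}^n}[w\cdot b=z].$$
Trivially $|\Sigma(w)|\ge1/\rho(w)$. The main ingredient of our algorithm is a converse.

\begin{theorem}[few subset sums]\label{thm:sums}
There is a constant $C$ such that $|\Sigma(w)|\le\rho(w)^{-C}$ for all $n$ and all $w\in\R^n$.
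\end{theorem}

Thus an integer linear form either has no large atom, or has so few values that its whole distribution can be computed exactly by dynamic programming. It matters for us that the theorem counts all subset sums, however unlikely they are.

\subsection{Related Work}
Robust versions of Chow's theorem were proved by Goldberg~\cite{Gol}, Servedio~\cite{Ser}, and in~\cite{OS,DDFS}. The bounds of~\cite{DDFS} are the best we know of, and we use their robustness theorem as the starting point of an iteration. Diakonikolas and Kane~\cite{DK} proved a version for threshold functions of higher degree, with Ackermann-type bounds. The idea that a poorly anti-concentrated form is close to one with small integer coefficients appears in~\cite{Gol,DDFS,DK}. Related ideas are the Diophantine rounding of Frank and Tardos~\cite{FT} and the least common denominator of Rudelson and Vershynin~\cite{RV}.

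The relation between $\rho(w)$ and $|\Sigma(w)|$ was studied by Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki~\cite{NPSW} in connection with bin packing. Jain, Sah and Sawhney~\cite{JSS} improved their bound, showing that $\rho(w)\ge2^{-\eta n}$ implies $|\Sigma(w)|\le2^{O(\sqrt\eta\, n)}$. Theorem~\ref{thm:sums} gives $2^{O(\eta n)}$, which is optimal up to the constant. The inverse Littlewood--Offord theorems of Tao and Vu~\cite{TV} and Nguyen and Vu~\cite{NV} give finer information when $\rho(w)\ge n^{-O(1)}$. They allow a set of exceptional coordinates, and their constants depend on the exponent. We need a bound that is uniform in $n$ and $\rho$.

\subsection{Proof Outline}
We use a dichotomy between anti-concentration and structure, as in the method by which Harsha, Klivans and Meka~\cite{HKM} bounded the sensitivity of polynomial threshold functions, which builds on the critical index of Servedio~\cite{Ser}. The method has two parts. First, a small perturbation rarely changes the sign of a form that is anti-concentrated. Second, an arbitrary form is handled by removing influential coordinates until what remains is \emph{regular}. Each removal is charged to a drop in variance, and a central limit theorem applies to the regular part.

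Our algorithm minimizes a convex loss that depends on $f$ only through $\chi(f)$. The obstacle is that the loss must be evaluated at vectors $w$ of superpolynomial length, where sampling is too inaccurate. We treat rounding as the perturbation. We round $w$ at finer and finer scales, and stop once the rounded form is anti-concentrated around zero, since further digits then no longer matter. Every form met on the way has a large atom. By Theorem~\ref{thm:sums} we can therefore compute with all of them exactly.

The second part of the method has an analogue in the proof of Theorem~\ref{thm:sums}. Variance cannot detect arithmetic structure, so we measure the influence of a coordinate by the entropy that it adds to a random subset sum. We sample the coordinates at rates $1,\frac12,\frac14,\dots$, and at each rate we remove coordinates until the rest are regular, charging each removal to a drop in entropy. A discrete form of Stam's inequality plays the role of the central limit theorem. It shows that a coordinate which survives to rate $2^{-j}$ can be repeated about $2^j$ times, for all coordinates at once, while the entropy grows by only a constant factor. The resulting random sum is smooth enough to hide a shift by any subset sum, and this bounds the number of subset sums.

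For Theorem~\ref{thm:robust} we show that a form which is concentrated near zero with probability $2^{-k}$ is nearly proportional to an integer vector of length $k^{O(k)}$. Subtracting a multiple of that vector shortens the weights and keeps the margin on almost all inputs. We repeat this until the form is anti-concentrated.

\section{Learning Theory Applications}\label{sec:learn}
In the $1$-RFA (restricted focus of attention) model of Ben-David and Dichterman~\cite{BD}, the learner names one coordinate before each example is drawn, and sees only that coordinate and the label. Under the uniform distribution, $\tilde O(n^2/\kappa^2)$ examples suffice to estimate $\chi(f)$ within $\kappa$, by Hoeffding's inequality. Theorem~\ref{thm:alg} then gives the following.

\begin{theorem}
LTFs are properly learnable to error $\eps$ in the uniform-distribution $1$-RFA model from $\tilde O(n^2)\cdot(1/\eps)^{O(\log\log(1/\eps))}$ examples, in time polynomial in the number of examples.
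\end{theorem}

We also obtain approximators with small weights.

\begin{theorem}\label{thm:weights}
Every LTF agrees, on all but an $\eps$ fraction of $\dpm^n$, with $\sign(u\cdot X)$ for some $u\in\Z^{n+1}$ with $\|u\|\le\sqrt n\cdot(1/\eps)^{O(\log\log(1/\eps))}$.
\end{theorem}

In both statements the previous exponent was $O(\log^2(1/\eps))$~\cite{DDFS}. In Theorem~\ref{thm:weights} each of the two factors is known to be necessary~\cite{Has,Ser}.

\section{Organization}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:sums} proves the structural result, Theorem~\ref{thm:sums}. Section~\ref{sec:robust}, which is independent of Section~\ref{sec:sums}, proves Theorems~\ref{thm:robust} and~\ref{thm:weights}. The algorithm is in Section~\ref{sec:alg}.

\section{Notation and Preliminaries}\label{sec:prelim}
\begin{enumerate}
\item Logarithms are natural, $H$ is Shannon entropy, and $I$ is mutual information. A \emph{fair bit} is uniform on $\{0,1\}$, and $\Bin(m)$ is a sum of $m$ independent fair bits.
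\item $\one_G$ is the indicator vector of $G\subseteq[n]$, and $\one=\one_{[n]}$.
\item $\tn{y}$ is the Euclidean distance from a number or vector $y$ to the nearest integer point. It satisfies the triangle inequality.
\item We set $\sign(0)=1$. When an LTF $f$ is fixed, the \emph{margin} of $w\in\R^{n+1}$ is the random variable $M_w=f(X)\,(w\cdot X)$. Note that $\E M_w^2=\|w\|^2$.
\end{enumerate}

\begin{definition}[loss]
For $\alpha,w\in\R^{n+1}$, let $\Loss_\alpha(w)=\E\max(|w\cdot X|,1)-\alpha\cdot w$. We write $\Loss_f$ for $\Loss_{\chi(f)}$.
\end{definition}

Thus $\Loss_f(w)=\E[\max(|M_w|,1)-M_w]$. This is a convex and $2$-Lipschitz function of $w$. Comparing integrands gives
\begin{equation}\label{eq:loss}
\E(1-M_w)_+\ \le\ \Loss_f(w)\ \le\ \Pr[|M_w|\le1]+2\E(-M_w)_+ .
\end{equation}

Besides Hoeffding's inequality and the basic properties of entropy, we use three results.

\begin{theorem}[Poisson log-Sobolev inequality, Wu~\cite{Wu}]\label{thm:wu}
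Let $N$ be a finite vector of independent Poisson variables of mean $\tau$, let $g$ be positive and bounded, and let $\varphi(y)=y\log y-y+1$. With $g=g(N)$ and $e_i$ the unit vectors,
$$\E[g\log g]-\E[g]\log\E[g]\le\tau\sum_i\E\left[g(N)\,\varphi\left(\frac{g(N+e_i)}{g(N)}\right)\right].$$
\end{theorem}

\begin{theorem}[De et al.~\cite{DDFS}]\label{thm:ddfs}
For $0<\delta\le1/2$ there is $\kappa=2^{-O(\log^3(1/\delta))}$ such that, for every LTF $f$ and every $g:\dpm^n\to[-1,1]$, $\|\chi(f)-\chi(g)\|\le\kappa$ implies $\E|f-g|\le\delta$.
\end{theorem}

\begin{theorem}[ellipsoid method, {\cite[Section~3.2]{GLS}}]\label{thm:ellipsoid}
Let $\mathcal K\subseteq\{z\in\R^{n+1}:\|z\|\le R\}$ be a closed convex set that contains a ball of radius $\gamma\le1\le R$. Suppose that an oracle, given a rational $w$, either accepts or returns a rational $c$ with $c\cdot z<c\cdot w$ for all $z\in\mathcal K$. Then, given $R$ and $\gamma$, an accepted point can be found in oracle-polynomial time in $n$ and $\log(R/\gamma)$.
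\end{theorem}

\section{Subset Sums of Concentrated Linear Forms}\label{sec:sums}
In this section we prove Theorem~\ref{thm:sums}. The group generated by $w_1,\dots,w_n$ is free abelian, so it has a homomorphism to $\Z$ that is injective on $\Sigma(w)$. We may therefore assume that the $w_i$ are integers. We may also discard those that are zero.

For $m\in\Z_{\ge0}^n$, let $S_m=\sum_iw_i\Bin(m_i)$, with independent binomials. This is a random subset sum of the list that contains $m_i$ copies of $w_i$. For a finitely supported random integer $Z$ and an independent fair bit $\xi$, let
$$\delta_i(Z)=H(Z+w_i\xi)-H(Z)=I(\xi\,;Z+w_i\xi).$$
By data processing, $\delta_i(Z)$ does not increase when an independent variable is added to $Z$. It is convex in the law of $Z$, because mutual information is convex in the channel.

\begin{definition}[entropy influence, regular sets]
For $t\in\R_{\ge0}^n$, let $N$ have independent Poisson coordinates with means $t_i$. Define
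$$F(t)=\sum_m\Pr[N=m]\,H(S_m),\qquad \lambda_i(t)=\sum_m\Pr[N=m]\,\delta_i(S_m).$$
A set $G\subseteq[n]$ is \emph{regular at rate $r$} if $\lambda_i(r\one_G)\le1/8$ for all $i\in G$.
\end{definition}

Differentiating the Poisson weights gives $\partial F/\partial t_i=\lambda_i$. Each $\lambda_i$ is nonnegative and is nonincreasing in every coordinate. Hence for $t,t'\ge0$,
\begin{equation}\label{eq:concave}
\sum_it'_i\,\lambda_i(t+t')\ \le\ F(t+t')-F(t)\ \le\ \sum_it'_i\,\lambda_i(t).
\end{equation}
Since $F(0)=0$, we also have $F(at)\le aF(t)$ for $a\ge1$.

Theorem~\ref{thm:sums} is the combination of the next two lemmas.

\begin{lemma}\label{lem:entropy}
$F(\one)=O(\log(1/\rho(w)))$.
\end{lemma}

\begin{lemma}\label{lem:count}
$\log|\Sigma(w)|=O(F(\one))$.
\end{lemma}

We first record how influence decays when independent sums are added. Part (i) below uses the projection argument behind Stam's inequality~\cite{Stam}. Part (ii) is the classical extraction of a Bernoulli part, as in Mineka's coupling~\cite{Min}.

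\begin{lemma}\label{lem:stam}
Let $Z,Z_1,\dots,Z_A$ be independent, finitely supported random integers.
\begin{enumerate}
\item[(i)] $\delta_i\big(Z_1+\dots+Z_A+w_i\Bin(A-1)\big)\le 2A^{-2}\sum_a\delta_i(Z_a)$, where the binomial is independent of the $Z_a$.
\item[(ii)] $Z$ has the law of $Z'+w_i\beta\xi$, where $\beta\in\{0,1\}$, the fair bit $\xi$ is independent of $(Z',\beta)$, and $\Pr[\beta=1]\ge1-\sqrt{2\delta_i(Z)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma=\E[(-1)^\xi\mid Z+w_i\xi]$. A bit with bias $\sigma$ has entropy between $\log2-\sigma^2$ and $\log 2-\sigma^2/2$. Therefore
\begin{equation}\label{eq:bias}
\tfrac12\E\sigma^2\le\delta_i(Z)\le\E\sigma^2 .
\end{equation}

(i) Take independent fair bits $\xi_a$. Let $\sigma_a=\E[(-1)^{\xi_a}\mid Z_a+w_i\xi_a]$ and $T=\sum_a(Z_a+w_i\xi_a)$. Then $\E[(-1)^{\xi_a}\mid T]=\E[\sigma_a\mid T]$. The left side does not depend on $a$, as $T$ is symmetric in the bits. So
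$$\E[(-1)^{\xi_A}\mid T]=\E\Big[\frac1A\sum_a\sigma_a\Bigm| T\Big].$$
The $\sigma_a$ are independent with mean zero, so this variable has second moment at most $A^{-2}\sum_a\E\sigma_a^2$. Now apply both inequalities of \eqref{eq:bias}.

(ii) Let $p$ be the law of $Z$, and let $r(z)=\min(p(z),p(z+w_i))$. Then $p(z)\ge\frac12(r(z)+r(z-w_i))$. Give $(Z',\beta)=(z,1)$ probability $r(z)$, and give $(z,0)$ the remaining probability $p(z)-\frac12(r(z)+r(z-w_i))$. This represents $Z$ as required, and
$$\Pr[\beta=0]=\tfrac12\sum_z|p(z)-p(z-w_i)|=\E|\sigma|\le\sqrt{2\delta_i(Z)}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $t,t'\in\R^n_{\ge0}$ with $\lambda_i(t')\le1/8$. For integers $A\ge1$ and $A'\ge4A$,
$$\lambda_i(At+A't')\le\frac{2\lambda_i(t)}{A}+e^{-A'/8}.$$
\end{lemma}
\begin{proof}
Write a Poisson vector of mean $At+A't'$ as a sum of $A$ independent Poisson vectors of mean $t$ and $A'$ of mean $t'$. Given these vectors, the random subset sum splits into independent summands $Z_1,\dots,Z_A$ and $Y_1,\dots,Y_{A'}$. Represent each $Y_b$ as $Y'_b+w_i\beta_b\xi_b$ by Lemma~\ref{lem:stam}(ii).

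Over all the randomness, the $\beta_b$ are independent. By Jensen's inequality each has mean at least $1-\sqrt{2\lambda_i(t')}\ge1/2$. Hoeffding's inequality gives $\Pr[\sum_b\beta_b<A]\le e^{-A'/8}$.

By convexity of $\delta_i$, it suffices to bound its average after conditioning on the Poisson vectors and on all the pairs $(Y'_b,\beta_b)$. The sum is then a translate of $\sum_aZ_a+w_i\Bin(\sum_b\beta_b)$. If $\sum_b\beta_b\ge A$, data processing and Lemma~\ref{lem:stam}(i) bound its $\delta_i$ by $2A^{-2}\sum_a\delta_i(Z_a)$, whose expectation is $2\lambda_i(t)/A$. Otherwise we use $\delta_i\le1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:entropy}}
\begin{proof}
We pass to a Poisson random walk, bound the gradient of its log-density by the log-density itself, and then run Herbst's argument to compare Shannon entropy with collision probability.

Let $\tau=1/16$ and $w_{-i}=-w_i$. In this proof $i$ ranges over $\{\pm1,\dots,\pm n\}$. Let $N_i$ be independent Poisson variables of mean $\tau$, and let $\mu$ be the law of $Y=\sum_iw_iN_i$. It is positive on the group generated by the $w_i$. A binomial with a Poisson$(1/8)$ number of trials is Poisson$(1/16)$, and conditioning does not increase entropy. So
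\begin{equation}\label{eq:FH}
F(\one)\le8F(\one/8)\le8H\Big(\sum_{i>0}w_iN_i\Big)\le8H(Y).
\end{equation}
By Fourier inversion, the bound $|\cos(y/2)|\le e^{-(1-\cos y)/4}$, and Parseval's identity,
\begin{equation}\label{eq:collision}
\rho(w)\le\frac1{2\pi}\int_0^{2\pi}\exp\Big(-\frac14\sum_{i>0}(1-\cos\theta w_i)\Big)\,d\theta=\sum_z\mu(z)^2 .
\end{equation}

\begin{claim}\label{clm:grad}
Let $\mu(z)>0$ and $L_i=\mu(z-w_i)/\mu(z)$. For $0\le s\le1$,
$$\tau\sum_i\varphi(L_i^s)\le60\,s^2\log(1/\mu(z)).$$
\end{claim}
\begin{proof}
The identity $(m_i+1)\Pr[N=m+e_i]=\tau\Pr[N=m]$ gives $\E[N_i\mid Y=z]=\tau L_i$. By Jensen's inequality,
$$\exp\Big(\tau\sum_iL_i\log L_i\Big)\le\E\Big[\prod_iL_i^{N_i}\Bigm|Y=z\Big]\le\frac1{\mu(z)}\exp\Big(\tau\sum_i(L_i-1)\Big).$$
That is, $\tau\sum_i\varphi(L_i)\le\log(1/\mu(z))$. The same identity and Jensen's inequality also give
$$L_{-i}\ge\E\Big[\frac{\tau}{N_i+1}\Bigm|Y=z\Big]\ge\frac1{16+L_i}.$$
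Since $e^4+4<60$, it now suffices to show that
$$\varphi(L_i^s)\le s^2\big(e^4\varphi(L_i)+4\varphi(L_{-i})\big).$$
Write $L_i=e^y$, and note that $\varphi(e^y)=\int_0^yre^r\,dr$. If $y\ge0$, then $\varphi(e^{sy})\le s^2\varphi(e^y)$. If $y<0$, then $\varphi(e^{sy})\le s^2y^2/2$, and there are two cases. For $-4\le y<0$ we have $y^2/2\le e^4\varphi(e^y)$. For $y<-4$ we have $L_{-i}\ge e^{|y|}-16\ge e^{|y|/2}$, and so $\varphi(L_{-i})\ge y^2/8$.
\end{proof}

Let $\psi(s)=-\log\E[\mu(Y)^s]$. Then $\psi(0)=0$ and $\psi'(0)=H(Y)$, and $\psi(1)\le\log(1/\rho(w))$ by \eqref{eq:collision}. Apply Theorem~\ref{thm:wu} to $g=\mu(Y)^s$, use Claim~\ref{clm:grad}, and divide by $\E g$. This gives
$$\psi(s)-s\psi'(s)\le60s^2\psi'(s)\qquad(0<s\le1).$$
Equivalently, $(60+1/s)\,\psi(s)$ is nondecreasing. Its limit at $0$ is $H(Y)$, so $H(Y)\le61\log(1/\rho(w))$. Together with \eqref{eq:FH} this proves the lemma.
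\end{proof}

\subsection{Proof of Lemma~\ref{lem:count}}
\begin{proof}
There are three steps: (1) remove influential coordinates, to get a regular set at each rate $2^{-j}$; (2) use these sets to find large rates $t^*$ at which $F$ is still $O(F(\one))$; (3) bound the number of subset sums in terms of $t^*$.

\medskip\noindent\emph{Step 1.} Let $G_{-1}=[n]$. In round $j=0,1,\dots$, start with $G=G_{j-1}$. While some $i\in G$ has $\lambda_i(2^{-j}\one_G)>1/8$, remove one such $i$. Call the resulting set $G_j$; it is regular at rate $2^{-j}$. Every coordinate is eventually removed, because $\lambda_i(t)\ge e^{-\|t\|_1}\log2$. Let $\ell(i)$ be the round in which $i$ is removed, and let
$$\Lambda_j=\sum_{i\in G_j}\lambda_i(2^{-j}\one_{G_j}).$$

Follow the value of $F(2^{-j}\one_G)$ through this process. It starts at $F(\one)$ and ends at $0$. By \eqref{eq:concave}, each removal in round $j$ lowers it by at least $2^{-j}/8$, and halving the rate after round $j$ lowers it by at least $2^{-j-1}\Lambda_j$. Hence
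\begin{equation}\label{eq:budget}
\frac18\sum_i2^{-\ell(i)}+\frac12\sum_{j\ge0}2^{-j}\Lambda_j\le F(\one).
\end{equation}

\noindent\emph{Step 2.} Let $t^*_i=5\cdot2^{\ell(i)}$. Then $t^*=5\cdot\one+\sum_{j\ge0}t^{(j)}$, where $t^{(j)}=5\cdot2^j\one_{G_j}$. The sum of the terms that precede $t^{(j)}$ is at least $t^{(j)}$ in every coordinate. So \eqref{eq:concave} and the monotonicity of $\lambda_i$ give
\begin{equation}\label{eq:up}
F(t^*)\le5F(\one)+\sum_{j\ge0}5\cdot2^j\sum_{i\in G_j}\lambda_i(t^{(j)}).
\end{equation}
Fix $i\in G_j$ and let $r=\ell(i)-1\ge j$. We apply Lemma~\ref{lem:smooth} with
$$t=2^{-j}\one_{G_j},\qquad A=4^j,\qquad t'=2^{-r}\one_{G_r},\qquad A'=4\cdot2^{j+r}.$$
Its hypothesis holds because $i\in G_r$ and $G_r$ is regular at rate $2^{-r}$. Also $At+A't'\le t^{(j)}$, since $G_r\subseteq G_j$. Using $e^{-y}\le y^{-2}$, we get
$$\lambda_i(t^{(j)})\le2\cdot4^{-j}\lambda_i(2^{-j}\one_{G_j})+16\cdot4^{-j-\ell(i)}.$$
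Substituting in \eqref{eq:up} gives $F(t^*)\le5F(\one)+10\sum_j2^{-j}\Lambda_j+160\sum_i4^{-\ell(i)}$. By \eqref{eq:budget},
\begin{equation}\label{eq:tstar}
F(t^*)+\sum_i\frac1{t_i^*}=O(F(\one)).
\end{equation}

\noindent\emph{Step 3.} Let $B$ be a random element of $\{0,1\}^n$ such that $w\cdot B$ is uniform on $\Sigma(w)$. Fix $m\in\Z^n_{\ge0}$, and let $V_i\sim\Bin(m_i)$ be independent of each other and of $B$. Then
\begin{align*}
\log|\Sigma(w)|\le H(w\cdot B+w\cdot V)&=H(S_m)+I(B\,;w\cdot(B+V))\\
&\le H(S_m)+I(B\,;B+V)\le H(S_m)+\sum_iI(B_i\,;B_i+V_i).
\end{align*}
The $i$th term of the last sum is at most the larger, over $b\in\{0,1\}$, of the relative entropy of $b+\Bin(m_i)$ from $\Bin(m_i+1)$. The two are equal by symmetry. For $b=1$ the likelihood ratio at $z$ is $2z/(m_i+1)$, which has variance $1/(m_i+1)$ under $\Bin(m_i+1)$. Relative entropy is at most this variance, so
$$\log|\Sigma(w)|\le H(S_m)+\sum_i\frac1{m_i+1}.$$
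Now average over a Poisson vector $m$ of mean $t^*$. Since $\E[1/(m_i+1)]\le1/t^*_i$, the lemma follows from \eqref{eq:tstar}.
\end{proof}

\section{Robustness of the Chow Parameters}\label{sec:robust}
We derive Theorems~\ref{thm:robust} and~\ref{thm:weights} from the following statement.

\begin{theorem}\label{thm:margin}
For every LTF $f$ there is $w\in\R^{n+1}$ with $\Loss_f(w)\le\eps$ and $\|w\|\le(1/\eps)^{O(\log\log(1/\eps))}$.
\end{theorem}

We first describe the forms that fail to be anti-concentrated, and then reduce an arbitrary LTF to the anti-concentrated case.

\subsection{Concentrated Linear Forms}

\begin{lemma}\label{lem:dirichlet}
For every integer $k\ge2$ there is $K=k^{O(k)}$ such that the following holds. If $\|w\|\ge K$ and $\Pr[|w\cdot X|\le1]\ge2^{-k}$, then there are $0<\theta\le1/4$ and a nonzero $u\in\Z^{n+1}$ with $\|\theta w-u\|\le1/(10k)$.
\end{lemma}
\begin{proof}
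We begin as in Hal\'asz's method~\cite{Hal}. Let $E=\{\theta\in[-1,1]:\tn{\theta w}^2\le k\}$. The function $y\mapsto\int_{-1}^1(1-|\theta|)\cos(\pi\theta y)\,d\theta$ is nonnegative, and is at least $4/\pi^2$ on $[-1,1]$. Also $\E\cos(\pi\theta\, w\cdot X)=\prod_{i=0}^n\cos(\pi\theta w_i)$ and $|\cos\pi y|\le e^{-2\tn y^2}$. Therefore
$$\frac4{\pi^2}\,2^{-k}\le\int_{-1}^1e^{-2\tn{\theta w}^2}d\theta\le|E|+2e^{-2k},$$
so $E$ has measure $|E|\ge2^{-k-2}$. We use this to show that $O(k)$ coordinates control all the others. Let $D=10^4k$.

\begin{claim}\label{clm:basis}
There is a set $J$ of fewer than $D$ coordinates with the following property. If $|\theta|\le1$ and $\tn{\theta w_i}\le1/(16D)$ for all $i\in J$, then $\tn{\theta w_i}<1/4$ for all $i$.
\end{claim}
\begin{proof}
Otherwise we can greedily choose $\theta_1,\dots,\theta_D\in[-1,1]$ and coordinates $i_1,\dots,i_D$ such that $\tn{\theta_aw_{i_a}}\ge1/4$, while $\tn{\theta_aw_{i_b}}\le1/(16D)$ for $b<a$. Let $\Theta,\Theta'$ be two independent random subset sums of $\theta_1,\dots,\theta_D$, and let
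$$p=\Pr\big[\tn{(\Theta-\Theta')w}\le2\sqrt k\,\big].$$
The set $\Theta+E$ lies in $[-D-1,D+1]$. By Cauchy--Schwarz,
$$\E|(\Theta+E)\cap(\Theta'+E)|=\int\Pr[y\in\Theta+E]^2\,dy\ge\frac{|E|^2}{2D+2}.$$
The intersection has measure at most $|E|$, and it is empty unless the event defining $p$ occurs. So $p\ge|E|/(2D+2)\ge2^{-k-3}/(D+1)$.

For an upper bound, write $\Theta-\Theta'=\sum_a\zeta_a\theta_a$, where the $\zeta_a$ are independent and equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Call $b$ \emph{far} if $\tn{\sum_{a\le b}\zeta_a\theta_aw_{i_b}}\ge1/8$. Whatever $\zeta_1,\dots,\zeta_{b-1}$ are, one of the choices $\zeta_b=0$ and $\zeta_b=1$ makes $b$ far. So $b$ is far with conditional probability at least $1/4$, and at least $D/8$ indices are far except with probability $e^{-D/32}$. If $b$ is far, then $\tn{(\Theta-\Theta')w_{i_b}}\ge1/16$, because the terms with $a>b$ contribute at most $1/16$. The $i_b$ are distinct, so $D/8$ far indices force $\tn{(\Theta-\Theta')w}^2\ge D/2048>4k$. Hence $p\le e^{-D/32}$, which contradicts the lower bound.
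\end{proof}

Let $m=20k^2$ and $K=2^{k+4}m(16Dm)^D$. The set $\{\theta\ge0:m\theta\in E\}$ lies in $[0,1/m]$ and has measure at least $2^{-k-3}/m$. Cut $\R/\Z$ into $16Dm$ equal arcs, and partition this set according to the arcs that contain $\theta w_i$ for $i\in J$. Some part has measure at least $2/K$. Subtracting two of its points gives a number $\theta$ with
$$\frac1K<\theta\le\frac1m,\qquad \tn{m\theta w}\le2\sqrt k,\qquad \tn{\theta w_i}\le\frac1{16Dm}\quad(i\in J).$$
Write $\theta w=u+e$, with $u$ a nearest integer vector. Claim~\ref{clm:basis} applies to $j\theta$ for each $j=1,\dots,m$, so $\tn{je_i}<1/4$ for all such $j$ and all $i$. By induction on $j$, $|je_i|<1/4$. Consequently $m\|e\|=\tn{m\theta w}\le2\sqrt k$, and $\|e\|\le1/(10k)$. Finally $u\ne0$, because $\|\theta w\|>1$.
\end{proof}

\subsection{Arbitrary LTFs}
The next lemma turns a robust Chow theorem into a weight vector.

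\begin{lemma}\label{lem:dual}
Suppose that $\|\chi(f)-\chi(g)\|\le\kappa$ implies $\E|f-g|\le\delta$ for all $g:\dpm^n\to[-1,1]$. Then there is $w$ with $\|w\|\le2/\kappa$ and $\Pr[M_w<1]\le2\delta$.
\end{lemma}
\begin{proof}
By the minimax theorem, with $\nu$ ranging over functions $\dpm^n\to[0,1]$,
$$\min_{\|v\|\le1/\kappa}\E(1-M_v)_+=\max_\nu\min_{\|v\|\le1/\kappa}\E[\nu\,(1-M_v)]=\max_\nu\big(\E\nu-\|\chi(\nu f)\|/\kappa\big).$$
If $\|\chi(\nu f)\|>\kappa$, the last expression is negative. Otherwise the hypothesis for $g=(1-\nu)f$ gives $\E\nu\le\delta$. So the minimum is at most $\delta$. Take $w=2v$ for a minimizer $v$, and apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:margin}]
Let $k$ be the larger of $\lceil\log_2(2/\eps)\rceil$ and a sufficiently large constant. Let $K$ be as in Lemma~\ref{lem:dirichlet}, and let $\delta=2^{-k^2}$. By Theorem~\ref{thm:ddfs} and Lemma~\ref{lem:dual}, there is $w$ with $\|w\|\le2^{O(k^6)}$ and $\Pr[M_w<1]\le2\delta$. We modify $w$ for as long as
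\begin{equation}\label{eq:loop}
\|w\|\ge K\qquad\text{and}\qquad\Pr\big[|w\cdot X|\le\|w\|/K\big]\ge2^{-k}.
\end{equation}

Suppose that \eqref{eq:loop} holds. Lemma~\ref{lem:dirichlet}, applied to $Kw/\|w\|$, gives $0<\theta\le1/4$ with $\theta w=u+e$, where $u$ is a nonzero integer vector and $\|e\|\le1/(10k)$. Replace $w$ by
$$w'=\theta^{-1}(u/2+e).$$
As $\|u\|\ge1$, we have $\|w'\|\le\frac23\|w\|$. By Hoeffding's inequality, $\Pr[|e\cdot X|>1/4]\le2e^{-3k^2}\le\delta$. (The law of $|e\cdot X|$ is unchanged if the constant coordinate of $X$ is given a random sign.) Consider a point with $|e\cdot X|\le1/4$. If $u\cdot X=0$, then $w'\cdot X=w\cdot X$. Otherwise $|u\cdot X|\ge1$, so $w\cdot X$ and $w'\cdot X$ both have the sign of $u\cdot X$, and $|w'\cdot X|\ge1/(4\theta)\ge1$. It follows that
$$\Pr[M_{w'}<1]\le\Pr[M_w<1]+\delta.$$

The process stops after $O(k^6)$ steps. The final $w$ has $\Pr[M_w<1]\le\delta'$, where $\delta'=O(k^6)\,2^{-k^2}\le2^{-k}$. In particular $w\neq0$. Let $w^*=Kw/\|w\|$. Whichever condition in \eqref{eq:loop} fails, we get $\Pr[|w^*\cdot X|\le1]\le2^{-k}$. Also $\Pr[M_{w^*}<0]\le\delta'$. By \eqref{eq:loss} and Cauchy--Schwarz,
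$$\Loss_f(w^*)\le2^{-k}+2K\sqrt{\delta'}\le2^{1-k}\le\eps,$$
since $K=k^{O(k)}$ and $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Take $w$ from Theorem~\ref{thm:margin} with $\Loss_f(w)\le\eps/4$. Since $f-g=f\,|f-g|$ and $|f-g|\le2$,
$$\E|f-g|\le\E\big[|f-g|\,M_w\big]+2\E(1-M_w)_+\le w\cdot(\chi(f)-\chi(g))+\eps/2 .$$
The first term is at most $\|w\|\,\|\chi(f)-\chi(g)\|$, which is at most $\eps/2$ for a large enough $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
For the same $w$, Markov's inequality gives $\Pr[M_w\le1/2]\le\eps/2$. Let $a=\sqrt{2(n+1)/\eps}$, and let $u$ be an integer vector nearest to $aw$. Then $\|u-aw\|^2\le(n+1)/4$, so $\Pr[|(u-aw)\cdot X|\ge a/2]\le\eps/2$. Outside these two events $\sign(u\cdot X)=f(X)$.
\end{proof}

\begin{remark}\label{rem:tight}
The exponent in Theorem~\ref{thm:robust} has the right order. For $n$ a power of two, H{\aa}stad~\cite{Has} gave an LTF for which every integer representation has a weight of size $2^{\Omega(n\log n)}$. Suppose that it satisfies the hypothesis of Lemma~\ref{lem:dual} with $\delta=2^{-n-2}$. The resulting $w$ has $M_w\ge1$ everywhere, so rounding $(n+1)w$ gives an exact representation with weights $O(n/\kappa)$. Hence $\kappa\le\delta^{\Omega(\log\log(1/\delta))}$.
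\end{remark}

\section{Reconstruction of LTFs}\label{sec:alg}
We now prove Theorem~\ref{thm:alg}. For $v\in\R^{n+1}$, let $q(v)=\Pr[|v\cdot X|\le1]$. Let $g_v(X)=\sign(v\cdot X)$ if $|v\cdot X|>1$, and $g_v(X)=0$ otherwise. Pointwise, $\max(|z\cdot X|,1)\ge1-|g_v(X)|+g_v(X)\,(z\cdot X)$, with equality for $z=v$. Thus for all $\alpha$ and $z$,
\begin{equation}\label{eq:tangent}
\Loss_\alpha(z)\ge q(v)+(\chi(g_v)-\alpha)\cdot z,\qquad\text{with equality for }z=v.
\end{equation}
The next lemma computes this affine function exactly, for a suitably scaled and rounded copy of any given vector.

\begin{lemma}\label{lem:round}
Let $1/\gamma\ge3$ be an integer, and let $w\in\mathbb Q^{n+1}$. In time polynomial in $n$, $1/\gamma$ and the bit length of $w$, one can compute an integer $j\ge0$, a rational vector $v$, and the exact values of $q(v)$ and $\chi(g_v)$, such that
\begin{enumerate}
\item $\|v\|\le\|w\|$ and $\|v-2^{-j}w\|_1\le\gamma$;
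\item $j=0$ or $q(v)\le\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T=(n+1)/\gamma$. Obtain $v^{(j)}$ by rounding each coordinate of $2^{-j}w$ towards zero to a multiple of $1/T$. Every $v^{(j)}$ has the first property. Start at the least $j\ge1$ for which $v^{(j)}=0$; there $q(v^{(j)})=1$. While $j>0$ and $q(v^{(j)})>\gamma$, decrease $j$ by one and compute $q(v^{(j)})$ and $\chi(g_{v^{(j)}})$. There are polynomially many steps, and the last vector has the second property.

It remains to carry out one step. We reach $v=v^{(j)}$ only if $q(v^{(j+1)})>\gamma$. Since $\|v-2v^{(j+1)}\|_1\le3\gamma\le1$, we then have $\Pr[|v\cdot X|\le3]>\gamma$. The interval $[-3,3]$ contains at most $7T$ multiples of $1/T$. So the integer vector $u=T(v_1,\dots,v_n)$ has $\rho(u)\ge\gamma/(7T)$, and Theorem~\ref{thm:sums} gives
$$|\Sigma(u)|\le(7T/\gamma)^{C}=\poly(n/\gamma).$$
The subset sums of any sublist of $u$ belong to $\Sigma(u)$. We can therefore list them with their multiplicities in polynomial time, by inserting one weight at a time into a sorted table. Doing this for $u$, and for $u$ with each single coordinate left out, gives the law of $v\cdot X$ and its law conditioned on each $X_i$. These determine $q(v)$ and $\chi(g_v)$.
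\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $\gamma=1/\lceil7/\eps\rceil$. By Theorem~\ref{thm:margin} we can fix an integer $R=(1/\eps)^{O(\log\log(1/\eps))}$, depending only on $\eps$, such that some $w^*$ has $\|w^*\|\le R-1$ and $\Loss_f(w^*)\le\gamma$. For a large enough $C$, the hypothesis gives $\|\alpha-\chi(f)\|\le\gamma/R$. This remains true after we clip the entries of $\alpha$ to $[-1,1]$. So $|\Loss_\alpha(z)-\Loss_f(z)|\le\gamma$ whenever $\|z\|\le R$. Define
$$\mathcal K=\{z:\|z\|\le R,\ \Loss_\alpha(z)\le4\gamma\}.$$
This set is closed and convex. It contains the ball of radius $\gamma$ around $w^*$, because $\Loss_f$ is $2$-Lipschitz.

We give an oracle for Theorem~\ref{thm:ellipsoid}. On input $w$, if $\|w\|>R$, return $c=w$. Otherwise run Lemma~\ref{lem:round} to get $j$ and $v$, and let $c=\chi(g_v)-\alpha$. We then know $\Loss_\alpha(v)=q(v)+c\cdot v$ exactly. There are two cases.

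\smallskip\noindent Case (i): $\Loss_\alpha(v)\le6\gamma$. Accept, and output $h=\sign(v\cdot X)$ with denominators cleared. As $\|v\|\le R$, \eqref{eq:loss} gives
$$\Pr[h\ne f]\le\Pr[M_v\le0]\le\Loss_f(v)\le7\gamma\le\eps.$$

\noindent Case (ii): $\Loss_\alpha(v)>6\gamma$. Return $c$. Since $\|c\|_\infty\le2$ and $\|v-2^{-j}w\|_1\le\gamma$,
$$q(v)+2^{-j}\,c\cdot w>4\gamma .$$
If $j>0$, then $q(v)\le\gamma$, which forces $c\cdot w>0$. So for every value of $j$ we have $q(v)+c\cdot w>4\gamma$. On the other hand, \eqref{eq:tangent} gives $q(v)+c\cdot z\le4\gamma$ for all $z\in\mathcal K$. Thus $c\cdot z<c\cdot w$ on $\mathcal K$, as required.

\smallskip
Each call takes polynomial time, and $\log(R/\gamma)=O(\log(1/\eps)\log\log(1/\eps))$. By Theorem~\ref{thm:ellipsoid}, Case (i) is reached in polynomial time.
\end{proof}

\begin{remark}
When $\chi(f)$ is given exactly, the algorithm does not need Section~\ref{sec:robust}. Every LTF has weights of size $2^{O(n\log n)}$ with margin at least $1$ everywhere~\cite{MTT}, so we may take $R=2^{O(n\log n)}$. Theorem~\ref{thm:margin} is used only to tolerate error in $\alpha$.
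\end{remark}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{BD} S.~Ben-David and E.~Dichterman. Learning with restricted focus of attention. \emph{J. Comput. Syst. Sci.} 56, 1998.
\bibitem{Chow} C.~K. Chow. On the characterization of threshold functions. In \emph{Proc. 2nd Symposium on Switching Circuit Theory and Logical Design}, 34--38, 1961.
\bibitem{DDFS} A.~De, I.~Diakonikolas, V.~Feldman and R.~A. Servedio. Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces. \emph{J. ACM} 61(2), 2014.
\bibitem{DK} I.~Diakonikolas and D.~M. Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). In \emph{STOC}, 2019. arXiv:1811.03491.
\bibitem{FT} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica} 7, 1987.
\bibitem{Gol} P.~W. Goldberg. A bound on the precision required to estimate a Boolean perceptron from its average satisfying assignment. \emph{SIAM J. Discrete Math.} 20, 2006.
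\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{Hal} G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8, 1977.
\bibitem{HKM} P.~Harsha, A.~Klivans and R.~Meka. Bounding the sensitivity of polynomial threshold functions. \emph{Theory of Computing} 10(1):1--26, 2014. arXiv:0909.5175.
\bibitem{Has} J.~H{\aa}stad. On the size of weights for threshold gates. \emph{SIAM J. Discrete Math.} 7, 1994.
\bibitem{JSS} V.~Jain, A.~Sah and M.~Sawhney. Anticoncentration versus the number of subset sums. \emph{Advances in Combinatorics}, 2021.
\bibitem{Min} J.~Mineka. A criterion for tail events for sums of independent random variables. \emph{Z. Wahrsch. Verw. Gebiete} 25, 1973.
\bibitem{MTT} S.~Muroga, I.~Toda and S.~Takasu. Theory of majority decision elements. \emph{J. Franklin Inst.} 271, 1961.
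\bibitem{NPSW} J.~Nederlof, J.~Pawlewicz, C.~M.~F. Swennenhuis and K.~W\k{e}grzycki. A faster exponential time algorithm for bin packing with a constant number of bins via additive combinatorics. In \emph{SODA}, 2021.
\bibitem{NV} H.~Nguyen and V.~Vu. Optimal inverse Littlewood--Offord theorems. \emph{Adv. Math.} 226, 2011.
\bibitem{OS} R.~O'Donnell and R.~A. Servedio. The Chow parameters problem. \emph{SIAM J. Comput.} 40, 2011.
\bibitem{RV} M.~Rudelson and R.~Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218, 2008.
\bibitem{Ser} R.~A. Servedio. Every linear threshold function has a low-weight approximator. \emph{Comput. Complexity} 16, 2007.
\bibitem{Stam} A.~J. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control} 2, 1959.
\bibitem{TV} T.~Tao and V.~Vu. Inverse Littlewood--Offord theorems and the condition number of random discrete matrices. \emph{Ann. of Math.} 169, 2009.
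\bibitem{Wu} L.~Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. \emph{Probab. Theory Related Fields} 118, 2000.
\end{thebibliography}
}

\end{document}
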